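\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\let\phi\varphi
\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Fix}{\mathsf{Fix}}
\newcommand{\Out}{\mathsf{Out}}

\title{Stallings graphs for fixed subgroups, and twisted conjugacy in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the twisted conjugacy problem is decidable in every hyperbolic group, and that the Stallings graph of the fixed subgroup of an automorphism can be computed. We also solve the conjugacy problem in every extension of a hyperbolic group by $\Z$. The algorithms are uniform in the group and in the automorphism.

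These results extend earlier ones on virtually free groups, surface groups and one-ended hyperbolic groups. We make no assumption on torsion, on residual finiteness or on the number of ends.
\end{abstract}

\section{Introduction}

A quasi-convex subgroup of a hyperbolic group is described by a finite fragment of its Schreier graph, called its \emph{Stallings graph}. Kharlampovich, Miasnikov and Weil \cite{KMW} compute this graph by a completion process. Starting from generators of the subgroup, they enlarge and fold a finite graph until a test shows that nothing is missing. Quasi-convexity guarantees that the process stops, although no bound on its length is known in advance. Questions on membership, intersections and conjugates are then answered on the graph.

The objective of this paper is to compute the Stallings graph of a subgroup for which no generators are given, namely the fixed subgroup $\Fix(\phi)$ of an automorphism $\phi$ of a hyperbolic group $G$. Neumann \cite{Neu} proved that it is quasi-convex. Its elements can be enumerated, and the difficulty is to know when they generate the whole subgroup. The inhomogeneous version of this question is the \emph{twisted conjugacy problem}: given $\phi$ and $u,v\in G$, decide whether $xu\phi(x)\inv=v$ for some $x\in G$.

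\begin{theorem}\label{thm:main}
There is an algorithm which, given a finite presentation of a hyperbolic group $G$, the images of the generators under an automorphism $\phi$, and elements $u,v\in G$,
\begin{itemize}
\item[(1)] decides whether $xu\phi(x)\inv=v$ for some $x\in G$;
\item[(2)] computes generators and the Stallings graph of $\Fix(\phi)$;
\item[(3)] computes the set of $n\in\Z$ such that $\phi^n(u)$ is conjugate to $v$.
\end{itemize}
\end{theorem}

It follows that the conjugacy problem is solvable in every group $G\rtimes_\phi\Z$ with $G$ hyperbolic (Corollary~\ref{cor:conj}).

Let us describe the method. Suppose that $G\rtimes_\phi\Z$ acts on a forest, and that an element $s$ outside $G$ fixes a vertex. The centralizer of $s$ in $G$ acts on the tree of points fixed by $s$, with a finite quotient. We build this quotient by a completion process, in which the folding steps are twisted conjugacy problems in the vertex groups. Stallings graphs tell us which edges remain to be added, and hence when to stop.

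A one-ended group comes with an invariant tree, its JSJ tree. A group with infinitely many ends need not have one, and this is the main obstacle. In Section~\ref{sec:tt} we replace the missing tree by a forest, made of the periodic points and the eigenrays of a train track map. We prove that one can compute in this forest, and that it captures everything which is not settled by exponential growth.

Theorem~\ref{thm:main} was known for smaller classes of groups. For free groups, (2) is due to Bogopolski and Maslakova \cite{BM}, see also Feighn and Handel \cite{FH}, and (3) to Brinkmann \cite{Bri}. Bogopolski, Martino, Maslakova and Ventura \cite{BMMV} deduced (1) and solved the conjugacy problem in free-by-cyclic groups. Bogopolski, Martino and Ventura \cite{BMV} proved (1) for virtually free and virtually surface groups, leaving hyperbolic groups open. Carvalho \cite{Car} computes fixed subgroups in virtually free groups. For torsion-free $G$, Dahmani and Krishna \cite{DK} showed that $G\rtimes_\phi\Z$ is hyperbolic relative to the mapping tori of the polynomially growing subgroups. We do not use their theorem.

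The closest result is that of Martino \cite{Mar}, who recently solved the conjugacy problem in cyclic extensions of \emph{one-ended} hyperbolic groups, also with the help of \cite{KMW}. The general case does not follow formally, since an automorphism of a free product can mix the factors with exponential growth. Our induction also needs more from the factors than their conjugacy problem, so we treat the one-ended case again.

Several of our tools are adapted from the theory of free groups. Train tracks and Nielsen paths come from \cite{BH,BFH}, bounded cancellation from \cite{Coo}, and the limit tree with its homotheties and eigenrays from \cite{GJLL}. Graphs made of Nielsen paths and rays are used in \cite{FH} to describe fixed subgroups.

The paper is organized as follows. Section~\ref{sec:prelim} introduces three problems on mapping tori. Section~\ref{sec:forests} solves them for elements acting on a suitable forest, and Section~\ref{sec:tt} constructs the forest of a train track map. Theorem~\ref{thm:main} is proved in Section~\ref{sec:algo}, and applications are given in Section~\ref{sec:appl}.

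\section{Hyperbolic groups and their mapping tori}\label{sec:prelim}

\subsection{Stallings graphs and quasi-convex subgroups}

Throughout, $G$ is a hyperbolic group given by a finite presentation. Hyperbolicity of a presentation is semi-decidable \cite{Pap}. One can compute the orders of elements, and a bound $M$ on the orders of the finite subgroups of $G$. One can decide whether two tuples are simultaneously conjugate, and compute generators of the centralizer of a tuple \cite{BuH}. The commensurator of an infinite cyclic subgroup is two-ended. The vertex groups of a splitting over virtually cyclic subgroups are quasi-convex \cite[Prop.~1.2]{Bow}.

The Stallings graph of $H\le G$ is the subgraph of the Schreier graph spanned by the loops at the vertex $H$ whose labels are geodesic words.

\begin{theorem}[{\cite[Thm~4.1 and Sec.~6]{KMW}, see also \cite{Kap}}]\label{thm:KMW}
Given generators of quasi-convex subgroups $H,K\le G$, one can compute their Stallings graphs, decide membership in $H$ and in $HK$, and compute generators of $H\cap K$. There are only finitely many double cosets $HgK$ such that $H\cap gKg\inv$ is infinite, and one can list representatives for them.
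\end{theorem}

A quasi-convex subgroup is hyperbolic, and its quasi-convexity constant, read on the Stallings graph, yields a presentation.

\begin{theorem}[{\cite{Neu}}]\label{thm:Neu}
The fixed subgroup of an automorphism of $G$ is quasi-convex.
\end{theorem}

We record an elementary fact.

\begin{lemma}\label{lem:powers}
In a group $F\rtimes\langle a\rangle$ with $|F|\le M$ and $a$ of infinite order, we have $(xa^j)^{M!}=a^{jM!}$ for all $x\in F$ and $j\in\Z$. In particular, the $M!$-th powers of the elements of a two-ended subgroup of $G$ form an infinite cyclic group.
\end{lemma}

\begin{proof}
Let $m=|\mathsf{Aut}(F)|$. Then $a^m$ is central, and the quotient by $\langle a^m\rangle$ has order $m|F|$, which divides $M!$. So $(xa^j)^{M!}$ is a power of $a$, and its exponent is read modulo $F$. In a two-ended group, the elements of infinite order lie in a single subgroup of the form $F\rtimes\Z$.
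\end{proof}

\subsection{Three problems}

Let $\Gamma=G\rtimes_\phi\langle t\rangle$, with $tgt\inv=\phi(g)$. The \emph{degree} of $gt^k$ is $k$. If $s\in\Gamma$ has non-zero degree, we write $\Fix(s)$ for its centralizer in $G$. Thus $\Fix(t)=\Fix(\phi)$. We consider the following problems for the pair $(G,\phi)$.
\begin{itemize}
\item[(O)] Given $s,s'$ of degree $1$ and $h\in G$, compute $\{n\in\Z\mid s^ns'^{-n}=h\}$.
\item[(C)] Given $g,g'\in G$, compute $\{n\in\Z\mid \phi^n(g)\text{ is conjugate to }g'\text{ in }G\}$.
\item[(T)] Given $s,s'$ of degree $1$, decide whether $xsx\inv=s'$ for some $x\in G$, and compute generators of $\Fix(s)$.
\end{itemize}
The sets in (O) and (C) are \emph{progressions}: each is empty or a coset of a subgroup of $\Z$, possibly a single point. A conjugator that is known to exist is found by enumeration.

An element $s$ of any non-zero degree has degree 1 in $G\langle s\rangle$, the mapping torus of the automorphism that it induces. So (O) and (T) apply to all non-zero degrees, at the cost of changing the automorphism. Problem (O) also covers orbits under conjugation, since
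\begin{equation}\label{eq:conj}
s^ngs^{-n}=g'\iff s^n(gsg\inv)^{-n}=g'g\inv .
\end{equation}
Finally, if $s$ has degree 1, its centralizer in $\Gamma$ is $\Fix(s)\times\langle s\rangle$, and its conjugates under $\Gamma$ and under $G$ are the same. Hence (T) amounts to the conjugacy problem and the computation of centralizers in $\Gamma$, for elements of degree 1.

\subsection{First cases and reductions}

We say that $(G,\phi)$ is \emph{basic} if $\Gamma$ is hyperbolic or $\phi$ has finite order in $\Out(G)$. This property is semi-decidable.

\begin{lemma}\label{lem:basic}
Problems {\rm(O)}, {\rm(C)} and {\rm(T)} are uniformly solvable for basic pairs.
\end{lemma}

\begin{proof}
We first find a central element $z$ such that $\langle z\rangle\cap G=1$ and $\bar\Gamma=\Gamma/\langle z\rangle$ is hyperbolic. If $\Gamma$ is hyperbolic, we take $z=1$. If $\phi^k$ is conjugation by $g$, then $z_0=g\inv t^k$ lies in the centralizer of $G$ in $\Gamma$. This subgroup is central-by-cyclic, hence abelian, and $t^k$ acts trivially on it. We take $z=\prod_{i=0}^{k-1}t^iz_0t^{-i}$. Then $G$ has finite index in $\bar\Gamma$.

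The quotient map is injective on each coset of $G$. So conjugacy and centralizers in $\Gamma$ are read in $\bar\Gamma$, which solves (C) and (T). For (O), let $a,b$ be the images of $s,s'$. The set $\{(m,n)\mid a^mb^{-n}=h\}$ is empty or a coset of $\{(m,n)\mid a^m=b^n\}$. By Theorem~\ref{thm:KMW}, we decide whether $h\in\langle a\rangle\langle b\rangle$, and we compute the latter subgroup from $\langle a\rangle\cap\langle b\rangle$ and the orders of $a$ and $b$. It remains to intersect with the diagonal.
\end{proof}

\begin{lemma}\label{lem:pairs}
If {\rm(C)} is solvable for $(G,\phi)$, then so is its analogue for pairs $(g_1,g_2)$ up to simultaneous conjugacy.
\end{lemma}

\begin{proof}
Using (C), we decide whether the conjugacy classes of $g_1$, $g_2$ and $g_1g_2$ are $\phi$-periodic. If one of them is not, there is at most one candidate $n$, and we test it.

If all three are periodic, the pairs $\phi^n(g_1,g_2)$ fall into finitely many conjugacy classes. Otherwise the Bestvina--Paulin construction \cite{Pau} would give an action of the free group of rank two on an $\mathbb R$-tree, without a global fixed point, in which both generators and their product are elliptic. This contradicts Serre's lemma. So the class of the pair is periodic. We find its period by enumeration and test each residue.
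\end{proof}

\begin{lemma}\label{lem:sub}
Let $K\le G$ be quasi-convex and normalized by an element $r$ of degree $k>0$. Suppose that {\rm(C)} is solvable for the automorphism of $K$ induced by $r$. Then {\rm(C)} is solvable in $G$ whenever $g$ or $g'$ lies in $K$ or has finite order.
\end{lemma}

\begin{proof}
By symmetry we consider $g$. If $g$ has finite order, its class is periodic and we test one period. Let $g\in K$ have infinite order. Then $\phi^{kn+i}(g)$ is conjugate to $g'$ if and only if $r^ngr^{-n}$ is conjugate in $G$ to $g''=\phi^{-i}(g')$. We may assume that $g''$ has infinite order. By Theorem~\ref{thm:KMW}, applied to $K$ and $\langle g''\rangle$, the conjugates of $g''$ lying in $K$ form finitely many $K$-classes, which we can list. We apply (C) in $K$ to each of them, for $0\le i<k$.
\end{proof}

\section{Forests and a completion process}\label{sec:forests}

\subsection{Effective forests}

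Let $\Gamma$ act without inversions on a forest $\F$. We write $G_c$ and $\Gamma_c$ for the stabilizers of a cell $c$, that is, of a vertex or an edge.

\begin{definition}\label{def:eff}
The forest $\F$ is \emph{effective} if its cells have names in a recursively enumerable set, if equality of cells, endpoints of edges and the action are computable, and if the following conditions hold.
\begin{itemize}
\item[(F1)] Each $G_c$ is quasi-convex. We can compute generators of $G_c$ and an element of $\Gamma_c$ of positive degree. We can decide whether two cells are in the same $G$-orbit.
\item[(F2)] For each edge $e$, the group $G_e$ is finite or two-ended. The edges with $G_e$ infinite form finitely many $G$-orbits, and so do the edges fixed by some element of degree 1. We can list these orbits.
\item[(F3)] An element of $\Gamma$ of infinite order preserves at most one component.
\end{itemize}
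\end{definition}

The path between two vertices of the same component is found by enumeration. If $\gamma$ is known to preserve the component of $y$, the paths $[y,\gamma y]$ and $[y,\gamma^2y]$ give its translation length, and a fixed vertex or a vertex of its axis.

If $G_e$ is infinite, we let $c_e$ generate the group of $M!$-th powers in $G_e$. Then $\gamma c_e\gamma\inv=c_{\gamma e}^{\pm1}$ for all $\gamma\in\Gamma$.

\begin{lemma}\label{lem:acyl}
Only finitely many edges have a $G$-stabilizer commensurable with a given two-ended subgroup. Consequently, the pointwise stabilizer in $G$ of a ray is finite. Every line contains an edge with finite $G$-stabilizer, or two consecutive edges whose $G$-stabilizers are infinite and not commensurable.
\end{lemma}

\begin{proof}
Let $E$ be the commensurator of the given subgroup. If $e$ and $ge$ are two such edges, then $g\in E$, and $G_e$ has finite index in $E$. The first claim now follows from (F2), and the others follow from the first.
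\end{proof}

In the rest of this section, $\F$ is effective. We assume that, for every vertex $v$, the problems (O), (C) and (T) are uniformly solvable for the automorphisms of $G_v$ induced by the elements of $\Gamma_v$ of non-zero degree.

\subsection{Orbits}

\begin{lemma}\label{lem:orbit}
Let $s$ have non-zero degree and fix a vertex $v$. Given vertices $y,y'$ in the component of $v$, one can compute the progression $\{n\mid s^ny=y'\}$.
\end{lemma}

\begin{proof}
We may assume that $d(v,y)=d(v,y')>0$, and we argue by induction on this distance. Let $e,e'$ be the first edges of $[v,y]$ and $[v,y']$. We first compute $D=\{n\mid s^ne=e'\}$. We may assume that $G_e$ and $G_{e'}$ are both finite or both infinite.

Suppose that they are finite. Choose $j\ge1$ and $r\in\Gamma_e$ with the same degree as $s^j$. Then $s^{jm+i}e=e'$ if and only if $s^{jm}r^{-m}$ belongs to the finite computable set $\{g\in G_v\mid ge=s^{-i}e'\}$. For $0\le i<j$, this gives finitely many instances of (O) in $G_v$.

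Suppose that they are infinite. Then $D$ is contained in $\{n\mid s^nc_es^{-n}=c_{e'}^{\pm1}\}$, which we compute by \eqref{eq:conj} and (O) in $G_v$. If this set is finite, we test its elements. Otherwise a non-trivial power of $s$ commutes with $c_e$. The $s$-orbit of $e$ is then finite by Lemma~\ref{lem:acyl}, and we run through it.

If $D$ has at most one element, a direct test concludes. If $D=n_0+k\Z$ with $k>0$, then $s^k$ fixes $e$. We replace $s$ by $s^k$, $y'$ by $s^{-n_0}y'$, and $v$ by the other endpoint of $e$.
\end{proof}

\begin{prop}\label{prop:O}
Problem {\rm(O)} is solvable when $s$, $s'$ and $h$ preserve a common component. Only {\rm(O)} is needed in the vertex groups.
\end{prop}

\begin{proof}
Let $y$ be a vertex of this component, and let $\ell,\ell'$ be the translation lengths of $s,s'$. Every solution $n$ satisfies
\begin{equation}\label{eq:dist}
d(s^{-n}y,s'^{-n}y)=d(y,hy).
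\end{equation}
Note that $d(y,s^ny)$ differs from $|n|\ell$ by at most $d(y,sy)$, and similarly for $s'$. If $\ell\ne\ell'$, then \eqref{eq:dist} bounds $|n|$.

Let $\ell=\ell'>0$. If $s$ and $s'$ have the same attracting end, the elements $s^{-n}s'^n$ ($n\ge0$) fix a common ray pointwise. By Lemma~\ref{lem:acyl}, two of them are equal, so $s^k=s'^k$ for some $k\ge1$. The same conclusion holds if the repelling ends agree. We therefore run two searches. The first looks for such a $k$, in which case $s^ns'^{-n}$ is periodic in $n$. The second follows the rays from $y$ towards the two attracting ends and towards the two repelling ends, until both pairs separate. In that case \eqref{eq:dist} bounds $|n|$. One of the searches stops.

Let $\ell=\ell'=0$, and let $s'$ fix $v'$. A solution satisfies $s^nv'=hv'$, and Lemma~\ref{lem:orbit} computes the set of such $n$. If this set is finite, we test it. If it is $n_0+k\Z$ with $k>0$, then $s^k$ fixes $v'$, and $n_0+km$ is a solution if and only if
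$$s^{km}s'^{-km}=s^{-n_0}hs'^{n_0}.$$
The right-hand side lies in $G_{v'}$, so this is an instance of (O) in $G_{v'}$.
\end{proof}

\subsection{Loxodromic elements}

\begin{prop}\label{prop:lox}
Assume that {\rm(O)} is solvable for all automorphisms of $G$. Let $u,u'\in\Gamma$ have the same degree, and let each act loxodromically on some component. Then one can compute $\{\gamma\in\Gamma\mid\gamma u\gamma\inv=u'\}$ as a finite union of sets
$$\{\gamma_ir_i^nu^m\mid n\in D_i,\ m\in\Z\},$$
where the $D_i$ are progressions. This solves {\rm(C)} and {\rm(T)} for such elements.
\end{prop}

\begin{proof}
On the axis of $u$, choose a segment $\sigma$ consisting of one or two edges as in Lemma~\ref{lem:acyl}. By (F3), a conjugator $\gamma$ maps this axis to the axis of $u'$. After multiplying $\gamma$ on the right by a power of $u$, we may assume that $\gamma\sigma$ is one of finitely many segments $\sigma'$. We claim that $\{\gamma\mid\gamma\sigma=\sigma'\}$ lies in a computable finite union of cosets $\gamma_i\langle r_i\rangle$, where each $r_i$ is trivial or has non-zero degree.

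Let $\sigma$ be an edge with finite $G$-stabilizer, and let $r\in\Gamma_\sigma$ have degree $k>0$. Then $\gamma=gt^jr^m$ with $0\le j<k$ and $g(t^j\sigma)=\sigma'$. There are finitely many such $g\in G$, and (F1) lets us list them.

Now let $\sigma$ consist of edges $e_1,e_2$ meeting at $v$, and let $r_v\in\Gamma_v$ have positive degree. In the same way, $\gamma=\gamma_0\delta$, where $\gamma_0$ belongs to a computable finite list and $\delta\in G_v\langle r_v\rangle$. Moreover $\delta$ conjugates $(c_{e_1},c_{e_2})$ to one of finitely many known pairs in $G_v$. For each pair, the set of such $\delta$ is empty or a coset of the centralizer of $(c_{e_1},c_{e_2})$ in $G_v\langle r_v\rangle$. Lemma~\ref{lem:pairs} gives the degrees that occur in the coset and in the centralizer. The centralizer meets $G$ in a finite computable group, because $c_{e_1}$ and $c_{e_2}$ have no common non-trivial power. The claim follows.

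It remains to solve $r_i^nur_i^{-n}=\gamma_i\inv u'\gamma_i$. This is immediate if $r_i=1$, and it is an instance of (O) otherwise, by \eqref{eq:conj}. The resulting description gives the degrees of the conjugators. For $u'=u$ it gives generators of the centralizer: take $u$, and the elements $\gamma_ir_i^n$ for at most two consecutive terms $n$ of each $D_i$.
\end{proof}

\subsection{A completion process}

Let $s$ have degree 1 and fix a vertex, and let $H=\Fix(s)$. By (F3), the cells fixed by $s$ form a tree $\F^s$, on which $H$ acts. We now construct the quotient, one vertex at a time.

The group $G$ acts on the pairs $(s',c)$, where $s'$ has degree 1 and fixes the cell $c$, by conjugation and translation. We can decide whether two pairs $(s_1,v_1)$ and $(s_2,v_2)$, with $v_1,v_2$ vertices, are in the same orbit: we move $v_1$ to $v_2$ using (F1), and then apply (T) in $G_{v_2}$. In particular, we can decide whether two vertices of $\F^s$ are in the same $H$-orbit. Problem (T) in $G_v$ also gives generators of $H_v=H\cap G_v$, for each $v\in\F^s$.

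\begin{lemma}\label{lem:edges}
The group $H$ has finitely many orbits of edges in $\F^s$. Given a vertex $v\in\F^s$, one can compute a finite set of edges of $\F^s$ at $v$ that meets every $H_v$-orbit of such edges.
\end{lemma}

\begin{proof}
Call a pair $(s',e)$ \emph{isolated} if $G_e$ is finite or $s'$ inverts $c_e$. For a given $e$, the element $s'$ ranges over one coset of $G_e$. If $s'$ inverts $c_e$, then $c_es'c_e\inv=c_e^2s'$, and $\langle c_e^2\rangle$ has finite index in $G_e$. By (F2), there are therefore finitely many $G$-orbits of isolated pairs, and we can list representatives $(s_j,e_j)$.

It follows that the edges $e$ for which $(s,e)$ is isolated form finitely many $H$-orbits. To find those at $v$, we test whether $(s_j,w)$ is in the orbit of $(s,v)$, for each $j$ and each endpoint $w$ of $e_j$. If $x$ carries the first pair to the second, we retain $xe_j$. Two choices of $x$ differ by an element of $H_v$.

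Every other edge $e$ of $\F^s$ satisfies $c_e\in H$. Write $e=ge_0$, where $e_0$ is one of the finitely many representatives of the edges with infinite $G$-stabilizer. Then $H\cap gG_{e_0}g\inv$ is infinite. By Theorems~\ref{thm:Neu} and~\ref{thm:KMW}, $g$ lies in one of finitely many double cosets $HgG_{e_0}$. This proves the first statement.

To find the edges of this kind at $v$, we apply Theorem~\ref{thm:KMW} in $G_v$. For each of the finitely many $G_v$-orbits of edges $e_0$ at $v$ with $G_{e_0}$ infinite, it lists the double cosets $H_vgG_{e_0}$ with infinite intersection. We retain the edges $ge_0$ that are fixed by $s$.
\end{proof}

\begin{prop}\label{prop:ell}
Problem {\rm(T)} is solvable when $s$ and $s'$ each fix a vertex.
\end{prop}

\begin{proof}
We start with a set $\V=\{v_0\}$, where $v_0\in\F^s$, and with an empty list $X$. As long as some $v\in\V$ has not been processed, we do the following.
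\begin{itemize}
\item[(a)] Add generators of $H_v$ to $X$, and list the edges at $v$ given by Lemma~\ref{lem:edges}.
\item[(b)] For each listed edge, with other endpoint $w$, decide whether $w=xv'$ for some $v'\in\V$ and $x\in H$. If so, \emph{fold}: add one such $x$ to $X$. If not, add $w$ to $\V$.
\end{itemize}
The vertices of $\V$ lie in distinct $H$-orbits, so the process stops by Lemma~\ref{lem:edges}.

At the end, the set $\langle X\rangle\V$ is closed under adjacency in the tree $\F^s$. So it contains all the vertices of this tree. If $h\in H$, then $hv_0=xv$ with $x\in\langle X\rangle$ and $v\in\V$. This forces $v=v_0$, whence $h\in xH_{v_0}\subseteq\langle X\rangle$. Thus $X$ generates $H$.

Finally, let $s'$ fix $v'$. Then $s'$ is conjugate to $s$ under $G$ if and only if $(s',v')$ is in the orbit of $(s,v)$ for some $v\in\V$.
\end{proof}

By (F3), an element that fixes a vertex is not conjugate to one that is loxodromic on a component. Together with Lemma~\ref{lem:sub}, the three propositions give the following statement.

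\begin{cor}\label{cor:tree}
Suppose that $\F$ is a tree. Then {\rm(O)} for $(G,\phi)$ reduces to {\rm(O)} in the vertex groups. Problems {\rm(C)} and {\rm(T)} reduce to the three problems in the vertex groups, and to {\rm(O)} for automorphisms of $G$.
\end{cor}

\section{The forest of a train track map}\label{sec:tt}

\subsection{Train track maps}

A \emph{splitting} is a minimal simplicial $G$-tree $T$, without inversions and not reduced to a point. A \emph{representative} of $\phi$ is a map $f\colon T\to T$ that sends edges to non-trivial edge paths and satisfies $f(gy)=\phi(g)f(y)$. We also require that there exist a cellular $\phi\inv$-equivariant map $f'\colon T\to T$. We call $f$ a \emph{train track map} if, for some $G$-invariant metric and some $\lambda>1$, every $f^n$ is injective on every edge and multiplies its length by $\lambda^n$, at constant speed.

We measure the size of a finitely generated group by its first $\ell^2$-Betti number $\beta$, which is finite and non-negative \cite{Luck}.

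\begin{lemma}\label{lem:beta}
Let a finitely generated subgroup $K\le G$ act on a tree with finite edge stabilizers and without a global fixed point. If $A$ is an infinite vertex stabilizer, then $\beta(A)\le\beta(K)-\frac1{2M}$.
\end{lemma}

\begin{proof}
The vertex fixed by $A$ lies in the minimal subtree. By induction on the number of orbits of edges in that subtree, it suffices to consider one orbit. The Mayer--Vietoris sequence gives $\beta(A*_C)=\beta(A)+\frac1{|C|}$ and $\beta(A*_CB)=\beta(A)+\beta(B)+\frac1{|C|}-\frac1{|B|}$, with $\frac1\infty=0$. Here $|C|\le M$ and $|B|\ge2|C|$.
\end{proof}

\begin{prop}\label{prop:exist}
If $G$ has infinitely many ends, then $\phi$ has a representative, on a splitting with finite edge stabilizers, that is either an automorphism of the tree or a train track map.
\end{prop}

\begin{proof}
The group $G$ has a splitting with finite edge stabilizers whose vertex stabilizers have at most one end \cite{Dun}. Its elliptic subgroups are permuted by $\phi$. We apply the relative train track theorem, due to Bestvina and Handel \cite{BH} for free groups, and to Sykiotis \cite{Syk} and Lyman \cite{Lym} for graphs of groups with finite edge groups. It provides a splitting $T_0$ with finite edge stabilizers, a $\phi$-equivariant map $f_0$ on $T_0$, and a proper subgraph $Y$ (the union of the vertices and the lower strata), such that:
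\begin{itemize}
\item $Y$ is invariant under $G$ and $f_0$, and the transition matrix on the orbits of edges outside $Y$ is irreducible;
\item if its Perron--Frobenius eigenvalue $\lambda$ exceeds 1 and $e$ is an edge outside $Y$, then no edge outside $Y$ cancels when $f_0^n(e)$ is tightened.
\end{itemize}
Collapsing the components of $Y$ gives a splitting $T$ and a $\phi$-equivariant map $f$. If $\lambda>1$, a Perron--Frobenius eigenvector gives the required metric. If $\lambda=1$, then $f$ permutes the orbits of edges. The orders of the edge stabilizers are constant along each cycle of this permutation, so $\phi(G_e)=G_{f(e)}$ and $f$ is bijective on edges. Hence $f$ is an automorphism.

To obtain $f'$, we check that $\phi$ permutes the infinite vertex stabilizers. Each of them, say $A$, is mapped into another one, $B$. Suppose that $\phi(A)\neq B$. In the tree obtained by twisting the action by $\phi$, the group $\phi(A)$ is a vertex stabilizer and $B$ has no fixed point. So $\beta(A)<\beta(B)$ by Lemma~\ref{lem:beta}. It follows that $\phi(A)=B$ along every cycle of the induced map on conjugacy classes of infinite vertex stabilizers. An arbitrary $A$ is sent by some $\phi^n$ into a class on such a cycle, hence into $\phi^n(A')$, where the class of $A'$ is on the cycle. Then $A\le A'$, and so $A=A'$.
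\end{proof}

For the rest of this section, $f$ is a train track map on a splitting $T$ with finite edge stabilizers. An element $gt^k$ with $k\ge0$ acts on $T$ as $gf^k$. It also acts on \emph{directions}, that is, on germs of segments issuing from a point. A point or a direction is \emph{periodic} if it is fixed by an element of positive degree.

Two directions at a point are in the same \emph{gate} if some $f^n$ identifies them. Two distinct directions in the same gate form an \emph{illegal turn}, which can only happen at a vertex. A geodesic without illegal turns is \emph{legal}. The map $f$ sends legal paths to legal paths and multiplies their lengths by $\lambda$.

The map $f'f$ is $G$-equivariant. So it fixes every vertex with infinite stabilizer, and $f$ is injective on these vertices.

\begin{lemma}\label{lem:per}
The map $f$ is bijective on periodic points and on periodic directions, so that $\Gamma$ acts on both sets. Gates are finite, and it is decidable whether a turn is illegal.
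\end{lemma}

\begin{proof}
Let $z$ be a point or a direction fixed by $s=ts_1$, of positive degree. Then $f(z)$ is fixed by $tst\inv$. Also $z=f(s_1z)$, and $s_1z$ is fixed by $s_1t$. Moreover $s\inv G_zs=G_z$. Indeed $s\inv G_zs$ contains $G_z$, which suffices if $G_z$ is finite. Otherwise $s\inv G_zs$ is elliptic because $f'$ exists, and $z$ is the only point fixed by $G_z$.

Suppose that $f(z)=f(z')$, where $z$ and $z'$ are fixed by $s$ and $s'$ of the same positive degree. Let $h=ss'^{-1}$. Then $z=sz=sz'=hz'$, and $(shs\inv)z=shz'=z$. Hence $h\in G_z$ and $z'=z$.

Let $m$ be the number of $G$-orbits of oriented edges. The image under $f^m$ of a direction at a vertex is periodic. So two such directions are in the same gate exactly when $f^m$ identifies them. Since edge stabilizers are finite, $f^m$ is finite-to-one on these directions.
\end{proof}

\subsection{The limit tree}

The pseudo-metrics $d_n(a,b)=\lambda^{-n}d(f^na,f^nb)$ decrease to a limit $d_\infty$. Let $\hat T$ be the completion of the associated metric space, and let $\pi\colon T\to\hat T$ be the natural map. Then $\hat T$ is an $\mathbb R$-tree, and $\pi$ is isometric on legal paths. We also write $d$ for the metric of $\hat T$.

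The map $f$ is onto, by minimality. So $\Gamma$ acts on $\hat T$, an element of degree $k$ acting as a homothety of ratio $\lambda^k$. An element $s$ of positive degree has a unique fixed point $P_s\in\hat T$.

\begin{lemma}\label{lem:limit}
There is a computable constant $C$ for which the following statements hold.
\begin{itemize}
\item[(1)] The set $\pi([a,b])$ lies within distance $C$ of $[\pi a,\pi b]$.
\item[(2)] If $y\in[a,b]$ and $\pi y$ is at distance more than $C$ from both $[\pi a,\pi a']$ and $[\pi b,\pi b']$, then $y\in[a',b']$.
\item[(3)] Distances between points of the form $\pi y$ or $P_s$ are computable to any precision.
\item[(4)] The stabilizer in $G$ of a direction at a point of $\hat T$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
The map $f'f$ moves points by a computably bounded amount. So $f(a)=f(b)$ implies a computable bound on $d(a,b)$. Hence $f([a,b])$ lies within a computable distance $C_0$ of $[fa,fb]$, for all $a,b$. Let $C=C_0/(\lambda-1)$. Iterating gives $d_n(a,y)+d_n(y,b)\le d_n(a,b)+2C$ for $y\in[a,b]$, and (1) follows. Statement (2) follows from (1) and the inclusion $[a,b]\subseteq[a,a']\cup[a',b']\cup[b',b]$.

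If $[a,b]$ has $I$ illegal turns, then (1) gives $d_\infty(a,b)\ge d(a,b)-2CI$. The path $[f^na,f^nb]$ has at most $I$ illegal turns, so $0\le d_n(a,b)-d_\infty(a,b)\le2CI\lambda^{-n}$. This computes $d_\infty$. If $s$ has degree $k>0$, then $s^{-n}\pi y$ is within $\lambda^{-kn}d_\infty(y,sy)/(\lambda^k-1)$ of $P_s$. Distances between such approximations are values of $d_\infty$, up to a known factor. This proves (3).

Let $K\le G$ fix a non-trivial arc of $\hat T$ pointwise. The arc contains $\pi(\alpha)$ for some non-trivial segment $\alpha$ of an edge. Choose $n$ such that the legal path $[a,b]=f^n(\alpha)$ is longer than $2C$, and let $g\in\phi^n(K)$. By (2), each $y\in[a,b]$ at distance more than $C$ from $a$ and $b$ lies on $[ga,gb]$. Since $\pi$ is injective on $[ga,gb]$ and $\pi(gy)=\pi y$, we have $gy=y$. So $\phi^n(K)$ fixes an edge, and $|K|\le M$. Every finitely generated subgroup of the stabilizer of a direction fixes an arc, so (4) follows.
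\end{proof}

\subsection{Nielsen paths}

A \emph{V-path} is a geodesic $[a,b]$ made of two legal \emph{legs} meeting at an illegal turn, such that $\pi a=\pi b$ and $f^na\ne f^nb$ for all $n$. The legs have the same length, which is at most $C$, and they have the same image under $\pi$. The geodesic $[fa,fb]$ is again a V-path.

A \emph{Nielsen path} is a V-path whose two endpoints are fixed by one element of positive degree. This element also fixes the two directions in which the path leaves its endpoints.

\begin{lemma}\label{lem:V}
There are finitely many $G$-orbits of V-paths.
\end{lemma}

\begin{proof}
Parametrize the legs as $a(u)$ and $b(u)$, for $0\le u\le\ell$, starting from the illegal turn. If $u<\ell$, then $\lambda^n(\ell-u)>C$ for large $n$. So $f^n$ identifies the two legs up to and slightly beyond $u$.

There are finitely many orbits of illegal turns, by Lemma~\ref{lem:per}. Fix one such turn, and build the legs outwards. Suppose that $0<u<\ell$ and that $a(u)$ or $b(u)$ is a vertex. These points are distinct and are identified by some $f^n$, so one of them has a finite stabilizer. At that point there are finitely many ways to continue. For each of them, the possible continuations of the other leg lie in a single gate, which is finite.

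Since $\ell\le C$, the number of such steps is bounded. So there are finitely many possibilities for the edges crossed by the legs. These edges determine $\ell$, as the least $u$ for which $a(u)$ and $b(u)$ are never identified.
\end{proof}

\begin{lemma}\label{lem:dec}
Let $a,b\in T$. For all large $n$, the geodesic $[f^na,f^nb]$ is a possibly empty concatenation of Nielsen paths and legal segments, and $d_\infty(f^na,f^nb)$ is the sum of the lengths of these legal segments.
\end{lemma}

\begin{proof}
The number of illegal turns does not increase under iteration, so we may assume that it is constant. Write $[a,b]=\alpha_0\cdots\alpha_m$, where the $\alpha_i$ are legal and are separated by illegal turns. No $\alpha_i$ is ever cancelled entirely.

For $1\le i\le m$, let $\ell_i$ be the supremum of the lengths of the segments on either side of the $i$-th turn that are identified by some iterate of $f$. Set $\ell_0=\ell_{m+1}=0$. Then $\ell_i+\ell_{i+1}$ is at most the length of $\alpha_i$. The supremum $\ell_i$ is not attained, because the turn remains illegal at every stage. So the subpath with legs of length $\ell_i$ around the $i$-th turn is a V-path.

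All cancellation takes place inside these V-paths, whose lengths stay bounded. The rest of $[a,b]$ consists of legal segments, which are stretched without cancellation. By Lemma~\ref{lem:V}, each V-path eventually becomes a Nielsen path.
\end{proof}

\subsection{The forest}

An \emph{eigenray} is a ray of $\hat T$ that starts at $P_s$ and is invariant under $s$, for some $s$ of positive degree. If $s$ fixes a direction at $P_s$, it stretches a small segment in this direction over itself. Hence it has a unique invariant ray in that direction.

If $s$ and $s'$ have the same positive degree and fix the same direction, then Lemmas~\ref{lem:limit}(4) and~\ref{lem:powers} give
\begin{equation}\label{eq:common}
s^{M!}=s'^{M!}.
\end{equation}
So an eigenray is determined by its initial direction.

In the same way, a periodic direction $\delta$ of $T$ extends to a legal ray $R_\delta$, invariant under an element that fixes $\delta$. Its image $\pi(R_\delta)$ is an eigenray.

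\begin{definition}
The graph $\F$ has two kinds of vertices: the periodic points of $T$, and the eigenrays. Its edges are the periodic directions of $T$. The direction $\delta$ at the point $z$ joins $z$ to $\pi(R_\delta)$. The \emph{origin} of a periodic point $z$ is $\pi z$, and the origin of an eigenray is its initial point.
\end{definition}

By Lemma~\ref{lem:per}, $\Gamma$ acts on $\F$ without inversions. The origin map is equivariant and constant on components. Note also that the endpoints of a Nielsen path are adjacent to a common eigenray, since its legs have the same image in $\hat T$.

\begin{prop}\label{prop:forest}
The graph $\F$ is a forest. Two vertices with the same origin lie in the same component. For every $s$ of positive degree, $P_s$ is the origin of a vertex.
\end{prop}

\begin{proof}
Let $\delta\neq\delta'$ be edges, at points $z$ and $z'$, with the same eigenray. By Lemma~\ref{lem:limit}(2), the rays $R_\delta$ and $R_{\delta'}$ have a common point far from $z$ and $z'$. It is at the same distance from $z$ and from $z'$, since $\pi$ is isometric on both rays. Hence $z\ne z'$, and the geodesic $[z,z']$ leaves $z$ along $\delta$ and leaves $z'$ along $\delta'$. A reduced path of $\F$ between periodic points therefore gives a concatenation of geodesics of $T$ without backtracking. So $\F$ has no cycle.

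Let $s$ have positive degree. If $P_s=\pi y$, then $d_\infty(y,sy)=0$. By Lemma~\ref{lem:dec}, for large $n$, the point $s^ny$ is fixed by $s$ or is an endpoint of a Nielsen path. So it is a periodic point with origin $P_s$. If $P_s\notin\pi(T)$, there is only one direction at $P_s$, because $\pi(T)$ is connected and dense. Then $P_s$ is the origin of exactly one vertex, an eigenray.

It remains to connect the vertices with a given origin $P\in\pi(T)$. Let $z,z'$ be periodic points with origin $P$. By Lemma~\ref{lem:dec}, $t^nz$ and $t^nz'$ are joined by Nielsen paths for large $n$. So they lie in the same component, and so do $z$ and $z'$.

Now let $\rho$ be an eigenray with origin $P$, invariant under $s$. We have seen that $P=\pi z$ for some periodic point $z$. Choose $y\in T$ with $\pi y\in\rho\setminus\{P\}$, and decompose $[s^nz,s^ny]$ as in Lemma~\ref{lem:dec}. Its first non-trivial legal segment starts at a periodic point with origin $P$. By the formula for $d_\infty$ in that lemma, $\pi$ maps this segment to an initial segment of $\rho$. Let $\delta$ be its initial direction. The directions $s^j\delta$ lie in finitely many $G$-orbits, so one of them is periodic. It is an edge of $\F$ joining $\rho$ to a periodic point.
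\end{proof}

\begin{prop}\label{prop:eff}
The forest $\F$ is effective. Its edges have finite $G$-stabilizers, and the $G$-stabilizer of a vertex is finite or is a vertex stabilizer of $T$.
\end{prop}

\begin{proof}
The second statement follows from Lemma~\ref{lem:limit}(4). An element of infinite order has at most one fixed point in $\hat T$: it is a homothety of ratio different from 1, or else Lemma~\ref{lem:limit}(4) applies. With Proposition~\ref{prop:forest}, this gives (F3).

We name a periodic point or direction by its position in $T$, together with an element of positive degree that fixes it. Edge lengths and positions may be taken to be real algebraic numbers, so all computations with these cells take place in $T$. The points $y$ with $f(y)\in Gy$ form finitely many $G$-orbits, which we can list. Apart from vertices, there is at most one for each passage of a path $f(e)$ over a translate of $e$, since $\lambda>1$. This gives (F2).

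We name an eigenray $\rho$ by a pair $(s,y)$, with $s$ of positive degree and $y\in T$, such that the segments $[P_s,\pi y]$ and $[P_s,s\pi y]$ overlap in an initial segment of $\rho$, of length $\varepsilon>0$. The set of such pairs is recursively enumerable by Lemma~\ref{lem:limit}(3).

Let $(s,y)$ and $(s',y')$ name $\rho$ and $\rho'$, with overlaps $\varepsilon$ and $\varepsilon'$. Taking powers, we may assume that $s$ and $s'$ have the same degree. If \eqref{eq:common} fails, then $\rho\ne\rho'$. If it holds, the two rays have the same origin $P$. The overlap of $[P,\pi y]$ and $[P,\pi y']$ then has length at least $\min(\varepsilon,\varepsilon')$ if $\rho=\rho'$, and length $0$ otherwise. So equality of eigenrays is decidable.

To complete (F1), we compute the set of all $x\in G$ with $x\rho=\rho'$. Let $P,P'$ be the origins. Pick $a\in T$, a number $r$ larger than $d(P,\pi a)$ and $d(P',\pi a)$, and a number $u>r+2C$. For large $n$, put $b=s^ny$ and $b'=s'^ny'$, so that $[P,\pi b]$ and $[P',\pi b']$ contain the initial segments of length $u$ of $\rho$ and $\rho'$. By continuity, we can find a point $w\in[a,b]$, interior to an edge, such that
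$$r+C<d(P,\pi w)<u-C.$$
Suppose that $x\rho=\rho'$. Then $[x\pi a,\pi a]$ lies in the ball of radius $r$ about $P'$, while $[x\pi b,\pi b']$ stays at distance at least $u$ from $P'$. By Lemma~\ref{lem:limit}(2), we have $xw\in[a,b']$. So $x$ maps the edge containing $w$ to one of finitely many known edges. Edge stabilizers are finite, so this leaves finitely many candidates, which we test.
\end{proof}

\subsection{Solving the three problems}

\begin{prop}\label{prop:tt}
The conclusions of Corollary~\ref{cor:tree} hold if $\phi$ has a train track representative on a splitting $T$ with finite edge stabilizers, the vertex groups being those of $T$.
\end{prop}

\begin{proof}
Finite groups give basic pairs. By Proposition~\ref{prop:eff}, the results of Section~\ref{sec:forests} therefore apply to $\F$. Each $s$ of positive degree preserves exactly one component, the one with origin $P_s$. We find it by searching for a path from some vertex $v$ to $sv$. Problem (T) is thus solved by Propositions~\ref{prop:lox} and~\ref{prop:ell}, once (O) is available.

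We can decide whether $P_s=P_{s'}$. Inequality is detected by Lemma~\ref{lem:limit}(3), and equality by finding a path between the two components.

Consider (O), and let $P=P_s$ and $P'=P_{s'}$. Note that $hP'=P_{hs'h\inv}$. A solution $n$ satisfies $s^nP'=hP'$, whence
$$\lambda^n\,d(P,P')=d(P,hP').$$
If exactly one of these two distances is zero, there is no solution. If neither is zero, we obtain upper and lower bounds on $n$. If both are zero, then $s$, $s'$ and $h$ preserve a common component, and Proposition~\ref{prop:O} applies.

Consider (C). The translation length of $g\in G$ on $\hat T$ is
$$\|g\|=\max\big(0,\ d_\infty(y,g^2y)-d_\infty(y,gy)\big),$$
for any $y\in T$. We claim that one of the following semi-decidable conditions holds:
\begin{itemize}
\item[(i)] $g$ fixes a vertex of $T$;
\item[(ii)] $g$ is loxodromic on a component of $\F$;
\item[(iii)] $\|g\|>0$.
\end{itemize}
Suppose that (i) and (iii) fail. Then $g$ fixes a point $\pi y$. For large $n$, the path $[f^ny,f^n(gy)]$ is non-trivial, since $\phi^n(g)$ is not elliptic in $T$. By Lemma~\ref{lem:dec}, it is a concatenation of Nielsen paths. So $\phi^n(g)$ preserves a component of $\F$, and hence so does $g$. The $G$-stabilizers of the vertices of $\F$ are elliptic in $T$, so (ii) holds.

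We find such a condition for $g$ and for $g'$. If either satisfies (i), we use Lemma~\ref{lem:sub}. If both satisfy (ii), we use Proposition~\ref{prop:lox}. In the remaining cases, we use the equality $\|\phi^n(g)\|=\lambda^n\|g\|$. It bounds $|n|$ if both elements satisfy (iii). It excludes all $n$ if one satisfies (iii) and the other (ii), since an element satisfying (ii) fixes a point of $\hat T$.
\end{proof}

\section{Effective computation}\label{sec:algo}

A \emph{certificate} for $(G,\phi)$ is an object of one of the following types.
\begin{itemize}
\item[(0)] A verification that the pair is basic.
\item[(1)] A splitting with finite edge stabilizers, and a representative of $\phi$ that is an automorphism of the tree or a train track map.
\item[(2)] A splitting with two-ended edge stabilizers, and a representative of $\phi$ that is an automorphism of the tree, such that for each vertex $v$, either $G_v$ is virtually free or $\Gamma_v$ has finite image in $\Out(G_v)$.
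\end{itemize}
When the representative is an automorphism, $\Gamma$ acts on the tree. After subdividing the edges to remove inversions, this tree is an effective forest, by Theorem~\ref{thm:KMW}.

\begin{prop}\label{prop:cert}
Every pair $(G,\phi)$ has a certificate, and it has one of type {\rm(0)} or {\rm(1)} if $G$ is virtually free. The certificates of each type can be enumerated.
\end{prop}

\begin{proof}
If $G$ is finite or two-ended, then $\Out(G)$ is finite. If $G$ has infinitely many ends, we use Proposition~\ref{prop:exist}. This covers the virtually free groups.

Let $G$ be one-ended, with a boundary that is not a circle. Bowditch's JSJ tree \cite{Bow} is invariant under all automorphisms and has two-ended edge stabilizers. Each vertex group is two-ended, hanging Fuchsian or rigid. Groups of the first two kinds are virtually free. For a rigid vertex group, the outer automorphisms that permute the classes of incident edge groups form a finite group, by Paulin's theorem and Rips theory, see \cite{Pau,Lev}. This gives type (2). If the tree is a point, then $\Out(G)$ is finite and we have type (0).

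If the boundary is a circle, then $G$ has a characteristic subgroup $S$ of finite index that is a closed orientable surface group \cite{CJ,Gab}. We apply the Nielsen--Thurston classification to the restriction of $\phi^2$ to $S$.
\begin{itemize}
\item If it is periodic, then $\phi$ has finite order in $\Out(G)$. Indeed, an automorphism of $G$ that is trivial on $S$ multiplies each generator by an element of the finite centralizer of $S$.
\item If it is pseudo-Anosov, then $\Gamma$ is hyperbolic, by Thurston's hyperbolization theorem \cite{Otal}.
\item Otherwise its canonical reduction system is non-empty \cite{BLM}. The image of $\Gamma$ in $\Out(S)$ is virtually cyclic, so it normalizes the group generated by some power of $\phi^2$, and therefore preserves this system. The dual tree has two-ended edge stabilizers and virtually free vertex stabilizers in $G$. It is a certificate of type (2).
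\end{itemize}

To enumerate splittings, we enumerate the finite graphs of hyperbolic groups with virtually cyclic edge groups, together with isomorphisms from their fundamental groups to $G$. Theorem~\ref{thm:KMW} lets us check minimality and compute in the Bass--Serre tree. The maps $f$ and $f'$, and the inverse of $f$ when there is one, are given by their values on finitely many cells. A metric is given by finitely many algebraic numbers.

The train track property says that $f$ stretches all edges by $\lambda$ and that the paths $f(e)$ are legal. This is decidable by Lemma~\ref{lem:per}, whose proof does not use the train track property. Finally, being virtually free and having finite order in $\Out(G_v)$ are semi-decidable conditions.
\end{proof}

\begin{theorem}\label{thm:three}
There is an algorithm which solves {\rm(O)}, {\rm(C)} and {\rm(T)}, given a finite presentation of a hyperbolic group $G$ and an automorphism $\phi$.
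\end{theorem}

\begin{proof}
We first treat virtually free groups. The algorithm searches for a certificate of type (0) or (1). In type (0) it applies Lemma~\ref{lem:basic}. In type (1) it applies Corollary~\ref{cor:tree} or Proposition~\ref{prop:tt}, calling itself on the vertex groups, which are again virtually free.

This recursion terminates. The bound $M$ is valid for all subgroups of $G$. By Lemma~\ref{lem:beta}, each infinite vertex group has a value of $\beta$ smaller than $\beta(G)$ by at least $\frac1{2M}$, and finite vertex groups give basic pairs. We may therefore argue by induction on $\lfloor2M\beta(G)\rfloor$. Problem (O) calls only the vertex groups, so it is solved for all automorphisms of $G$. Problems (C) and (T) call only the vertex groups and problem (O) for automorphisms of $G$.

For an arbitrary hyperbolic group, the algorithm searches for a certificate of any type. Types (0) and (1) are handled as above, with recursive calls to the general algorithm. In type (2) it applies Corollary~\ref{cor:tree}, and it handles the vertex groups by the algorithm for virtually free groups or by Lemma~\ref{lem:basic}. The same induction proves termination.
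\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $x(ut)x\inv=xu\phi(x)\inv t$, so (1) is problem (T) for $s=ut$ and $s'=vt$. Problem (T) for $s=t$ gives generators of $\Fix(\phi)$. This subgroup is quasi-convex by Theorem~\ref{thm:Neu}, so Theorem~\ref{thm:KMW} computes its Stallings graph. Statement (3) is problem (C).
\end{proof}

\section{Applications to algorithmic problems}\label{sec:appl}

\subsection{Conjugacy in extensions}

\begin{cor}\label{cor:conj}
There is an algorithm which, given a hyperbolic group $G$, an automorphism $\phi$ and two elements of $G\rtimes_\phi\Z$, decides whether these elements are conjugate.
\end{cor}

\begin{proof}
Conjugate elements have the same degree $k$. If $k=0$, we use (C). If $k\ne0$, then $s$ and $s'$ are conjugate if and only if $t^ist^{-i}$ is conjugate to $s'$ under $G$, for some $0\le i<|k|$. This is decided by (T).
\end{proof}

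Bogopolski, Martino and Ventura \cite{BMV} proved the next statement for kernels with a solvable twisted conjugacy problem. By Theorem~\ref{thm:main}, every hyperbolic group satisfies their hypothesis.

\begin{cor}
Let $1\to G\to E\to Q\to1$ be exact, with $G$ hyperbolic and $Q$ torsion-free hyperbolic. The conjugacy problem is solvable in $E$ if and only if one can decide whether two given elements of $G$ are conjugate in $E$.
\end{cor}

\subsection{Fixed subgroups}

Combining Theorem~\ref{thm:main}(2) with Theorem~\ref{thm:KMW} and \cite[Sec.~6]{KMW} gives the following.

\begin{cor}
Given finitely many automorphisms of a hyperbolic group, one can compute the Stallings graph, a quasi-convexity constant and a presentation of their common fixed subgroup. One can decide whether this subgroup is trivial, finite or almost malnormal, and whether it is equal to a given finitely generated subgroup that is known to be quasi-convex.
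\end{cor}

\begin{remark}
Our algorithm halts on every input. So the size of the Stallings graph of $\Fix(\phi)$ is bounded by a computable function of the presentation and of $\phi$. For quasi-convex subgroups given by generators, the length of the completion process admits no computable bound \cite[Sec.~5]{KMW}. We do not obtain an explicit bound, since the certificates are found by exhaustive search. The proof also uses the invertibility of $\phi$ throughout, and it says nothing about endomorphisms.
\end{remark}

\end{document}
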